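\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\Fh{\mathcal F_h}
\newcommand\e{\varepsilon}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp G\r{a}rding inequalities on closed sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a scalar classical symbol whose real part is nonnegative over a closed set $F\subset\R^d$, we prove that the associated operator satisfies the sharp G\r{a}rding inequality, with a gain of one full derivative, on functions supported in $F$. Nothing is assumed about $F$, and the constant does not depend on it. This was known in a half-space under an extra hypothesis on the symbol at the boundary. The proof applies the Phragm\'en--Lindel\"of principle to a quantization of the flow of the symbol in complex time. For systems, we show that the gain is one derivative on $C^{1,1}$ domains, and that the best gain valid on all closed sets, or on all convex sets, is $2/3$.
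\end{abstract}

\maketitle

\section{Introduction}

Let $a$ be a scalar or matrix-valued symbol in the class $S^m$, so that
\[
|\partial_x^\alpha\partial_\xi^\beta a(x,\xi)|\le C_{\alpha\beta}\langle\xi\rangle^{m-|\beta|},\qquad (x,\xi)\in\R^d\times\R^d,\quad \langle\xi\rangle=(1+|\xi|^2)^{1/2},
\]
and let $\op(a)=a(x,D)$. If $\re a=(a+a^*)/2$ is nonnegative everywhere, then
\begin{equation}\label{garding}
\re(\op(a)u,u)\ge -C\|u\|_{H^{(m-\theta)/2}}^2
\end{equation}
with \emph{gain} $\theta=1$. This is the sharp G\r{a}rding inequality of H\"ormander \cite{H1} and, for systems, of Lax and Nirenberg \cite{LN}.

Suppose now that, for some closed set $F\subset\R^d$, we only know that
\begin{equation}\label{hyp}
\re a(x,\xi)\ge0\qquad\text{for all }(x,\xi)\in F\times\R^d .
\end{equation}
Does \eqref{garding} still hold, with $\theta=1$, for $u$ supported in $F$? The question does not reduce to the classical one, even in a half-space: the symbol $x_1\langle\xi\rangle$ has no smooth nonnegative extension across $\{x_1=0\}$. The usual proofs average the symbol over distances $|\xi|^{-1/2}$ in $x$. They therefore see its negative values outside $F$, and give only $\theta=1/2$.

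\medskip

We prove that for scalar symbols the answer is yes, for every closed set. This follows from a semiclassical inequality, Theorem \ref{th:VW}. If $a$ is scalar and bounded with all its derivatives, and $V,W$ are \emph{arbitrary} Borel functions bounded from below, then
\begin{equation}\label{intro:VW}
\re a(x,\xi)+V(x)+W(\xi)\ge0\quad\Longrightarrow\quad \re a(x,hD)+V(x)+W(hD)\ge-Ch,
\end{equation}
where $C$ does not depend on $V$ and $W$.

The mechanism is the following. Take $a$ real, and quantize the flow $e^{iz(a+V+W)/h}$ of the symbol, for complex times $z$. When $z$ is real, $V$ and $W$ contribute only unitary factors, one on each side, so that their regularity is irrelevant. When $\im z\ge0$, the sign condition keeps the flow bounded. The maximum principle then carries the real-time bounds to imaginary times, where they yield \eqref{intro:VW}.

\medskip

Our results on \eqref{garding} are these:

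\smallskip

$\bullet$\, In Section \ref{sec:scalar} we prove \eqref{garding} with $\theta=1$ for scalar symbols and all closed sets (Theorem \ref{th:scalar}). No larger gain is possible, even in a half-plane. We also deduce from \eqref{intro:VW} a stability theorem for difference schemes on arbitrary domains, and the existence of a probability measure on phase space which has the exact position and momentum marginals of a given state and reproduces its expectation values up to $O(h)$.

\smallskip

$\bullet$\, In Section \ref{sec:systems} we treat systems, by a different argument (Theorem \ref{th:systems}). The gain is $1$ on uniformly $C^{1,1}$ domains and $2/3$ on all closed sets. An explicit $2\times2$ symbol on a convex subset of $\R^3$ shows that $2/3$ cannot be improved. Thus scalar operators and systems, which obey the same sharp G\r{a}rding inequality in $\R^d$, behave differently on rough domains.

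\medskip

Three comments on earlier work are in order.

\smallskip

$\bullet$\, \emph{The problem.} G\r{a}rding inequalities on a manifold with boundary were studied by Lerner and Saint Raymond \cite{LS}; see also \cite{SR} for differential operators. The closest result that we know is due to H\'erau \cite{He}. He considers the above question for closed regular regions, and answers it for operators of order one when $F$ is a half-space, under a supplementary hypothesis on the degeneracy of the symbol at the boundary. Here both restrictions are removed, and systems are included.

\smallskip

$\bullet$\, \emph{The tools in the scalar case.} Deducing a G\r{a}rding inequality from upper bounds for the quantized flow of the symbol is a technique of Texier \cite[Section 4]{Te}, who obtains in this way all gains $\theta<1$ for $F=\R^d$. The use of the maximum principle for an analytic family of operators goes back to Stein \cite{St}; our use of it resembles the proof of the multivariate Golden--Thompson inequality in \cite{SBT}. Caustics are neutralized by a power of a Hessian determinant, a device of Sogge and Stein \cite{SS} and of Phong and Stein \cite{PS}. We prove the version that we need.

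\smallskip

$\bullet$\, \emph{The tools for systems.} We use a variant of the Friedrichs symmetrization \cite{Fr}. The exponent $2/3$ is what a plain localization gives, and is familiar from the theory of Lipschitz symbols (see \cite{Ta}). We claim no novelty for that lower bound, but for its optimality with smooth symbols on convex sets, and for the gain $1$ on regular domains. The counterexample is akin to the nonnegative matrix symbols with indefinite quantization in \cite{H2,Br}.

\section{The Flow Lemma}\label{sec:flow}

For $0<h\le1$, let $\Fh$ be the unitary semiclassical Fourier transform and let $\op_h(a)=a(x,hD)$:
\begin{align*}
\Fh u(\xi)&=(2\pi h)^{-d/2}\int e^{-ix\cdot\xi/h}u(x)\,dx,\\
\op_h(a)u(x)&=(2\pi h)^{-d/2}\int e^{ix\cdot\xi/h}a(x,\xi)\Fh u(\xi)\,d\xi .
\end{align*}
We write $C_b^\infty$ for the smooth functions that are bounded with all their derivatives, $|a|_r=\max_{|\alpha|\le r}\sup|\partial^\alpha a|$, and $\|\cdot\|$ for the norm of $L^2$ or of an operator on $L^2$. The standard facts that we use are collected in Section \ref{sec:app}.

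Let $a\in C_b^\infty(\R^{2d})$ be real and scalar. For real $\tau$, the operator $\op_h(e^{i\tau a/h})$ is an oscillatory integral operator with phase
\[
\phi(x,\xi)=x\cdot\xi+\tau a(x,\xi).
\]
We would like its norm to be $1+O(\tau^2)$ for small $\tau$, and polynomially bounded for large $\tau$, uniformly in $h$. In general neither is true. For small $\tau$ the norm is only $1+O(\tau)$. For larger $\tau$ it may blow up as $h\to0$, because the phase degenerates at the zeros of
\[
J(\tau,x,\xi)=\det\big(\Id+\tau M(x,\xi)\big),\qquad M=(\partial_{x_i}\partial_{\xi_j}a)_{1\le i,j\le d}.
\]
Both defects can be repaired by an amplitude that is a polynomial in time. By \eqref{calculus}, we have $\op_h(a)^*=\op_h(a+hc)$, with $c$ bounded in $C_b^\infty$ uniformly in $h$. For $z\in\C$ we set
\begin{equation}\label{def:T}
b=\frac i2\,c-(d+1)\tr M,\qquad q(z)=J(z)^{d+1}(1+zb),\qquad T(z)=\op_h\big(q(z)e^{iza/h}\big).
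\end{equation}
For fixed $h$, the map $T$ is smooth in operator norm, by \eqref{CV}. Since $\partial_zq(0)=ic/2$,
\begin{equation}\label{T'}
T(0)=\Id,\qquad T'(0)=\frac i{2h}\big(\op_h(a)+\op_h(a)^*\big).
\end{equation}

\begin{lem}[Flow Lemma]\label{lem:flow}
There are integers $r$ and $N$, depending only on $d$, such that if $a$ is real and $|a|_r\le1$, then
\[
\|T(\tau)\|\le(1+\tau^2)^N\qquad\text{for all }\tau\in\R,\ 0<h\le1 .
\]
\end{lem}

\begin{proof}
The estimates below involve a number of derivatives of $a$ that depends only on $d$, and $r$ is chosen larger than this number. It is enough to find $C,\tau_0>0$, depending only on $d$, such that
\begin{align}
\|T(\tau)\|^2&\le1+C\tau^2&&\text{for }|\tau|\le\tau_0,\label{small}\\
\|T(\tau)\|&\le C(1+|\tau|)^C&&\text{for }\tau\in\R.\label{large}
\end{align}

\smallskip

\emph{First step: small times.} The operator $G(\tau)=T(\tau)T(\tau)^*$ has kernel
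\[
(2\pi h)^{-d}\int e^{i(x-y)\cdot(\xi+\tau A(x,y,\xi))/h}\,q(\tau,x,\xi)\,\overline{q(\tau,y,\xi)}\,d\xi,
\]
where $A(x,y,\xi)=\int_0^1\nabla_xa(y+s(x-y),\xi)\,ds$. We use Kuranishi's change of variables. Choose $\tau_0$ so that the matrix $\tau_0\partial_\xi A$ has norm at most $1/2$. For $|\tau|\le\tau_0$, the map $\xi\mapsto\eta=\xi+\tau A(x,y,\xi)$ is a diffeomorphism of $\R^d$. Its inverse $\Xi(\tau,x,y,\eta)$ is such that $\Xi-\eta$ is bounded with all its derivatives in $(\tau,x,y,\eta)$. Hence, in the notation of \eqref{CV}, $G(\tau)=\mathrm{Op}_h(\sigma(\tau))$ with
\[
\sigma(\tau,x,y,\eta)=\frac{q(\tau,x,\xi)\,\overline{q(\tau,y,\xi)}}{\det(\Id+\tau\partial_\xi A(x,y,\xi))}\bigg|_{\xi=\Xi(\tau,x,y,\eta)} .
\]
To justify the computation, perform it on $T(\tau)\chi(\e hD)T(\tau)^*$, with $\chi\in C_c^\infty$ and $\chi(0)=1$. The integrals then converge absolutely, and the resulting amplitudes $\chi(\e\Xi)\sigma$ are bounded in $C_b^\infty$ and converge locally uniformly to $\sigma$ as $\e\to0$.

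The derivatives of $\sigma$ in $(\tau,x,y,\eta)$ are bounded independently of $h$. By \eqref{CV}, it follows that $\|G''(\tau)\|\le C$ for $|\tau|\le\tau_0$. By \eqref{T'}, $G(0)=\Id$ and $G'(0)=T'(0)+T'(0)^*=0$. Taylor's formula gives \eqref{small}.

\smallskip

\emph{Second step: counting preimages.} In the rest of this proof, $X\lesssim Y$ means $X\le C(1+|\tau|)^CY$ with $C=C(d)$. Fix $\tau$ and $x_0$, and let
\[
\kappa(\xi)=\nabla_x\phi(x_0,\xi)=\xi+\tau\nabla_xa(x_0,\xi).
\]
The Jacobian determinant of $\kappa$ is $J(\xi):=J(\tau,x_0,\xi)$. We claim that
\begin{equation}\label{count}
\sum_{\xi:\ \kappa(\xi)=\zeta}|J(\xi)|^d\lesssim1\qquad\text{for all }\zeta\in\R^d .
\end{equation}
If $\xi\ne\xi'$ are two preimages of $\zeta$, then by Cramer's rule and Taylor's formula
\[
|J(\xi)|\,|\xi'-\xi|\lesssim|\kappa'(\xi)(\xi'-\xi)|\lesssim|\xi'-\xi|^2 .
\]
Thus $|\xi-\xi'|\ge\e\max(|J(\xi)|,|J(\xi')|)$, for some $\e\in(0,1]$ depending only on $\tau$ and $d$, with $\e^{-1}\lesssim1$. The open balls $B(\xi,\e|J(\xi)|/2)$, for $\xi\in\kappa^{-1}(\zeta)$, are therefore disjoint. Since $|\kappa(\xi)-\xi|\lesssim1$ and $|J|\lesssim1$, they all lie in a ball of center $\zeta$ and radius $\lesssim1$. Comparing volumes, we get \eqref{count}.

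By the area formula and \eqref{count}, for every $\eta\in\R^d$,
\[
\int|J(\xi)|^{d+1}\Big\langle\frac{\kappa(\xi)-\eta}{\sqrt h}\Big\rangle^{-d-1}d\xi
=\int\Big\langle\frac{\zeta-\eta}{\sqrt h}\Big\rangle^{-d-1}\sum_{\kappa(\xi)=\zeta}|J(\xi)|^d\,d\zeta\lesssim h^{d/2}.
\]
Without the factor $|J|^{d+1}$, the integral on the left is at most $\int\langle\kappa(\xi)-\eta\rangle^{-d-1}d\xi\lesssim1$, again because $|\kappa(\xi)-\xi|\lesssim 1$. Altogether,
\begin{equation}\label{area}
\int\big(|J(\xi)|+\sqrt h\big)^{d+1}\Big\langle\frac{\nabla_x\phi(x_0,\xi)-\eta}{\sqrt h}\Big\rangle^{-d-1}d\xi\lesssim h^{d/2}.
\end{equation}
The same bound holds with the roles of $x$ and $\xi$ exchanged, since the Jacobian determinant of $x\mapsto\nabla_\xi\phi(x,\xi_0)$ is $J(\tau,x,\xi_0)$.

\smallskip

\emph{Third step: wave packets.} Fix a real $\chi\in C_c^\infty(B(0,1))$ with $\|\chi\|=1$, and let
\[
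e_{p,p'}(x)=h^{-d/4}\chi\Big(\frac{x-p}{\sqrt h}\Big)e^{ix\cdot p'/h},\qquad p,p'\in\R^d.
\]
By Plancherel's theorem, $v\mapsto(2\pi h)^{-d/2}(v,e_{p,p'})$ is an isometry from $L^2(\R^d)$ into $L^2(\R^{2d})$. So $\|T(\tau)\|$ is at most the norm of the operator on $L^2(\R^{2d})$ with kernel $(2\pi h)^{-d}\Gamma$, where
\begin{align*}
\Gamma(x_0,\eta;\xi_0,y)&=\big(T(\tau)\Fh^{-1}e_{\xi_0,-y},\,e_{x_0,\eta}\big)\\
&=\frac{h^{-d}}{(2\pi)^{d/2}}\iint e^{i(\phi(x,\xi)-x\cdot\eta-y\cdot\xi)/h}\,q(\tau,x,\xi)\,\chi\Big(\frac{x-x_0}{\sqrt h}\Big)\chi\Big(\frac{\xi-\xi_0}{\sqrt h}\Big)\,dx\,d\xi .
\end{align*}
Substitute $(x,\xi)=(x_0,\xi_0)+\sqrt h\,X$, so that $|X|\le2$ and the factor $h^{-d}$ disappears. Up to a constant of modulus one, the exponential becomes $e^{iX\cdot Z+i\psi(X)}$, where
\[
Z=(Z_1,Z_2)=h^{-1/2}\big(\nabla_x\phi(x_0,\xi_0)-\eta,\ \nabla_\xi\phi(x_0,\xi_0)-y\big)
\]
and $\psi$ is real, with derivatives $\lesssim1$. As a function of $X$, the determinant $J$ and its derivatives are $\lesssim|J(\tau,x_0,\xi_0)|+\sqrt h$. Integrating by parts $2d+2$ times, we find
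\[
|\Gamma|\lesssim\big(|J(\tau,x_0,\xi_0)|+\sqrt h\big)^{d+1}\langle Z_1\rangle^{-d-1}\langle Z_2\rangle^{-d-1}.
\]
We integrate first in $y$, which gives a factor $h^{d/2}$, and then in $\xi_0$, using \eqref{area}. This yields $\iint|\Gamma|\,dy\,d\xi_0\lesssim h^d$. Symmetrically, $\iint|\Gamma|\,d\eta\,dx_0\lesssim h^d$. Schur's test proves \eqref{large}.
\end{proof}

We can now pass from real to imaginary times.

\begin{theo}\label{th:VW}
There are $C$ and $r$, depending only on $d$, with the following property. Let $a\in C_b^\infty(\R^{2d})$ be scalar, and let $V,W:\R^d\to\R\cup\{+\infty\}$ be Borel functions, bounded from below, such that
\[
\re a(x,\xi)+V(x)+W(\xi)\ge0\qquad\text{for all }(x,\xi)\in\R^{2d}.
\]
Then for all $0<h\le1$ and $u\in L^2(\R^d)$,
\begin{equation}\label{VW}
\re(\op_h(a)u,u)+\int V|u|^2\,dx+\int W|\Fh u|^2\,d\xi\ge-Ch\,|a|_r\|u\|^2 .
\end{equation}
\end{theo}

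\begin{proof}
By \eqref{calculus}, the imaginary part of $a$ contributes $O(h|a|_r\|u\|^2)$ to the left-hand side. So we may assume that $a$ is real and, by homogeneity, that $|a|_r\le1$. If $V,W\ge-L$ with $L\ge0$, then replacing them with $\min(V,L+1)$ and $\min(W,L+1)$ preserves the hypothesis and does not increase the left-hand side. So we may assume that $V$ and $W$ are bounded, and then, by density, that $u$ is a Schwartz function with $\|u\|=1$.

Let $p=a+V(x)+W(\xi)\ge0$ and, with $q$ as in \eqref{def:T},
\[
f(z)=(2\pi h)^{-d/2}\iint e^{ix\cdot\xi/h}\,q(z,x,\xi)\,e^{izp(x,\xi)/h}\,\Fh u(\xi)\,\overline{u(x)}\,dx\,d\xi .
\]
The integral converges absolutely and $f$ is entire. For $\im z\ge0$ we have $|e^{izp/h}|\le1$, and $q$ is a polynomial in $z$ with bounded coefficients. Hence $f$ grows at most polynomially in the upper half-plane, with a constant that depends on $h$ and $u$. For real $\tau$,
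\[
f(\tau)=\big(T(\tau)\,e^{i\tau W(hD)/h}u,\ e^{-i\tau V/h}u\big),
\]
so that $|f(\tau)|\le(1+\tau^2)^N=|1-i\tau|^{2N}$ by Lemma \ref{lem:flow}. The Phragm\'en--Lindel\"of principle, applied to $f(z)(1-iz)^{-2N}$ in the upper half-plane, gives
\begin{equation}\label{imag}
\re f(it)\le(1+t)^{2N},\qquad t\ge0 .
\end{equation}
Both sides equal $1$ at $t=0$. If $E$ denotes the left-hand side of \eqref{VW}, then $f'(0)=iE/h$ by \eqref{T'}. Differentiating \eqref{imag} at $t=0$, we obtain $-E/h\le2N$.
\end{proof}

\section{Application: the sharp G\r{a}rding inequality on closed sets}\label{sec:scalar}

\begin{theo}\label{th:scalar}
Let $m\in\R$, let $F\subset\R^d$ be closed, and let $a\in S^m$ be a scalar symbol satisfying \eqref{hyp}. Then
\[
\re(\op(a)u,u)\ge-C\|u\|_{H^{(m-1)/2}}^2\qquad\text{for all }u\in H^{m/2}(\R^d)\text{ with }\supp u\subset F.
\]
The constant $C$ depends only on $d$, $m$ and finitely many seminorms of $a$. It does not depend on $F$.
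\end{theo}

From now on $F$ is nonempty, and
\[
\rho(x)=\min(\dist(x,F),1).
\]
If $b\in C_b^\infty$ is scalar or matrix-valued and satisfies \eqref{hyp}, the mean value theorem gives
\begin{equation}\label{lip}
\re b(x,\xi)+\sqrt d\,|b|_1\,\rho(x)\ge0\qquad\text{on }\R^{2d}.
\end{equation}
A dyadic decomposition in frequency does not preserve supports. The next lemma shows that the leakage outside $F$ is harmless. We state it for systems, in view of Section \ref{sec:systems}.

\begin{lem}\label{lem:LP}
Let $F$ be closed, $n\ge1$ and $0<\theta\le1$. Assume that there are $C_0$ and $r$ such that
\begin{equation}\label{G}
\re(\op_h(b)v,v)\ge-C_0|b|_r\big(h^\theta\|v\|^2+\|\rho v\|\,\|v\|\big)
\end{equation}
for all $0<h\le1$, all $v\in L^2$, and all $b\in C_b^\infty(\R^{2d};\C^{n\times n})$ that satisfy \eqref{hyp} and vanish for $|\xi|\ge4$. Then \eqref{garding} holds for every $n\times n$ symbol $a\in S^m$ satisfying \eqref{hyp} and every $u\in H^{m/2}$ supported in $F$. The constant depends only on $d,n,m,C_0,r$ and finitely many seminorms of $a$.
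\end{lem}

\begin{proof}
Take a smooth real partition $\sum_{j\ge0}\varphi_j(\xi)^2=1$, with $\varphi_0$ supported in $\{|\xi|\le2\}$ and $\varphi_j=\varphi(2^{-j}\cdot)$ for $j\ge1$, where $\varphi$ is supported in $\{1/2\le|\xi|\le2\}$. Let $A=\op(a)$, $u_j=\varphi_j(D)u$ and $s=(m-1)/2$.

The symbols $c_j$ of the commutators $[A,\varphi_j(D)]$ are bounded in $S^{m-1}$. Hence $A-\sum_j\varphi_j(D)A\varphi_j(D)$ has symbol $\sum_jc_j\varphi_j\in S^{m-1}$, and
\[
\Big|(Au,u)-\sum_j(Au_j,u_j)\Big|\le C\|u\|_{H^s}^2 .
\]
Next, $Au_j=2^{jm}\op_h(b_j)u_j$, with $h=2^{-j}$ and $b_j(x,\xi)=2^{-jm}a(x,2^j\xi)\psi(\xi)$. Here $\psi\ge0$ is a cutoff equal to $1$ on $\supp\varphi$ and supported in $\{1/4\le|\xi|\le4\}$; for $j=0$ it equals $1$ on $\supp\varphi_0$ and is supported in $\{|\xi|\le4\}$. The $b_j$ are bounded in $C_b^\infty$. By \eqref{G},
\[
\sum_j\re(Au_j,u_j)\ge-C\|u\|_{H^{(m-\theta)/2}}^2-C\sum_j\big(2^{j(s+1)}\|\rho u_j\|\big)\big(2^{js}\|u_j\|\big).
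\]
The term $j=0$ is harmless, so that it remains to prove
\begin{equation}\label{leak}
\sum_{j\ge1}2^{2j(s+1)}\|\rho u_j\|^2\le C\|u\|_{H^s}^2\qquad\text{if }\supp u\subset F.
\end{equation}

Let $k$ be the convolution kernel of $\varphi(D)$, and fix an integer $L>|s|$. Choose $\chi\in C_c^\infty(B(0,1))$ equal to $1$ near $0$, and $\omega_\alpha\in C_c^\infty(B(0,1))$ such that $\int x^\beta\omega_\alpha=\delta_{\alpha\beta}$ for $|\alpha|,|\beta|<L$. For $l\ge0$, put
\[
k_l^0=(1-\chi(2^{-l}\cdot))k,\qquad k_l=k_l^0-\sum_{|\alpha|<L}\Big(\int x^\alpha k_l^0\,dx\Big)\omega_\alpha .
\]
Every Schwartz seminorm of $k_l$ is $O(4^{-l})$, and the moments of $k_l$ of order less than $L$ vanish. Therefore $|\widehat{k_l}(\xi)|\le C4^{-l}\min(|\xi|^L,|\xi|^{-L})$. By Plancherel's theorem, the functions $u_{j,l}=2^{jd}k_l(2^j\cdot)*u$ satisfy
\begin{equation}\label{ujl}
\Big(\sum_{j\ge1}2^{2js}\|u_{j,l}\|^2\Big)^{1/2}\le C4^{-l}\|u\|_{H^s}.
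\end{equation}
Moreover $k_l-k\in C_c^\infty(B(0,2^l))$. As $u$ is supported in $F$, we have $u_j(x)=u_{j,l}(x)$ whenever $\dist(x,F)\ge2^{l-j}$. Distinguishing the cases $2^j\rho(x)<1$ and $2^l\le2^j\rho(x)<2^{l+1}$, we obtain the pointwise bound
\[
2^j\rho\,|u_j|\le|u_j|+\sum_{l\ge0}2^{l+1}|u_{j,l}| .
\]
With \eqref{ujl} and Minkowski's inequality, this proves \eqref{leak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:scalar}]
By \eqref{lip}, Theorem \ref{th:VW} applies to a scalar $b$ satisfying \eqref{hyp}, with $V=\sqrt d\,|b|_1\rho$ and $W=0$. This gives \eqref{G} with $n=\theta=1$ and constants that depend only on $d$. We conclude by Lemma \ref{lem:LP}.
\end{proof}

\subsection{Comparison with the Fefferman--Phong inequality}

For real scalar symbols and $F=\R^d$, inequality \eqref{garding} holds with $\theta=2$ \cite{FP}. The following simple example shows that this improvement disappears entirely in the presence of a boundary.

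\begin{prop}\label{prop:opt}
Let $F=\{x\in\R^2:x_1\ge0\}$ and $m\in\R$. There is a real $a\in S^m$ satisfying \eqref{hyp} such that \eqref{garding} fails on $C_c^\infty(\{x_1>0\})$ for every $\theta>1$.
\end{prop}

\begin{proof}
Choose a real $v\in C_c^\infty(0,\infty)$ with $\int v\,dt=1$ and $\int tv\,dt=-1$. Then $\re(\hat v\,\overline{\widehat{tv}})<0$ near the origin. Hence $\gamma:=\re(t\beta(D)v,v)<0$ for some nonnegative $\beta\in C_c^\infty(\R)$. Take $w\in C_c^\infty(\R)$ with $\|w\|=1$ and, for $\lambda\ge1$, set
\[
u_\lambda(x)=\lambda^{1/2}e^{i\lambda x_2}v(\lambda x_1)w(x_2),\qquad a(x,\xi)=\chi(x)\,x_1\,\psi(\xi_2)\,\xi_2^m\,\beta(\xi_1/\xi_2).
\]
Here $\chi\in C_c^\infty$ is nonnegative and equals $1$ on the supports of all the $u_\lambda$, and $\psi\ge0$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. In the frequency variables $\zeta$ given by $\xi=(\lambda\zeta_1,\lambda+\zeta_2)$, dominated convergence shows that, as $\lambda\to\infty$,
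\[
\re(\op(a)u_\lambda,u_\lambda)=\lambda^{m-1}(\gamma+o(1)),\qquad\|u_\lambda\|^2_{H^{(m-\theta)/2}}=O(\lambda^{m-\theta}).\qedhere
\]
\end{proof}

\subsection{Application to difference schemes}

The sharp G\r{a}rding inequality was used in \cite{LN} to prove stability of difference schemes in the whole space. For that purpose an error $O(h)$ is needed, since it is compounded over $O(1/h)$ time steps. Theorem \ref{th:VW} gives such an error on any domain. Let $a(x,\xi)=\sum_{\nu\in\Z^d}c_\nu(x)e^{i\nu\cdot\xi}$ be a finite sum, with scalar $c_\nu\in C_b^\infty(\R^d)$, so that $\op_h(a)u(x)=\sum_\nu c_\nu(x)u(x+h\nu)$.

\begin{cor}
Assume that $|a|\le1$ on $F\times\R^d$. Let $A_h$ be the operator on $\ell^2(F\cap h\Z^d)$ defined by $A_hU(x)=\sum_\nu c_\nu(x)U(x+h\nu)$, where $U=0$ outside $F$. Then $\|A_h^k\|\le e^{Ckh}$ for all $k\ge0$ and $0<h\le1$, with $C$ independent of $F$.
\end{cor}

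\begin{proof}
On $F_h=\{\dist(\cdot,F)\le h\}$ we have $1-|a|^2\ge-Ch$. Apply Theorem \ref{th:VW} to $1-|a|^2$, with $W=0$, $V=Ch$ on $F_h$ and $V=+\infty$ elsewhere. Since $\op_h(a)^*\op_h(a)=\op_h(|a|^2)+O(h)$, we get $\|\op_h(a)u\|^2\le(1+C'h)\|u\|^2$ for $u$ supported in $F_h$. Given a finitely supported $U\in\ell^2(F\cap h\Z^d)$, take $u=\sum_xU(x)1_{B(x,\e)}$, divide by the volume of $B(0,\e)$ and let $\e\to0$. This gives $\|A_h\|^2\le1+C'h$.
\end{proof}

\subsection{Application to joint distributions of position and momentum}

The Wigner function of a state has the correct position and momentum marginals, but changes sign in general. Its Gaussian regularization is nonnegative, but has the wrong marginals. Nonnegative distributions with the correct marginals are described in \cite{CZ}, and the problem of finding one close to the Wigner function is considered in \cite{RR}. The dual form of Theorem \ref{th:VW} says that positivity and exact marginals together cost only $O(h)$, uniformly in the state.

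\begin{cor}
There are $C$ and $r$, depending only on $d$, such that for every $0<h\le1$ and every $u\in L^2(\R^d)$ with $\|u\|=1$, some probability measure $\mu$ on $\R^{2d}$ has marginals $|u|^2dx$ and $|\Fh u|^2d\xi$ and satisfies
\[
\Big|(\op_h(a)u,u)-\int a\,d\mu\Big|\le Ch\,|a|_r\qquad\text{for all scalar }a\in C_b^\infty(\R^{2d}).
\]
\end{cor}

\begin{proof}
The set $\Pi$ of probability measures with these marginals is convex, and compact for narrow convergence. For $a$ real, bounded and continuous, Kantorovich duality \cite[Theorem 1.3]{V} states that
\[
\min_{\mu\in\Pi}\int a\,d\mu=\sup\Big(-\int V|u|^2\,dx-\int W|\Fh u|^2\,d\xi\Big),
\]
the supremum being over bounded continuous $V,W$ with $a+V(x)+W(\xi)\ge0$. Let $B$ be the set of real $a\in C_b^\infty$ with $|a|_r\le1$, and let $\Phi(\mu,a)=\int a\,d\mu-\re(\op_h(a)u,u)$. By Theorem \ref{th:VW}, $\sup_B\min_\Pi\Phi\le Ch$. The function $\Phi$ is affine and continuous in each variable and $\Pi$ is compact, so the minimax theorem \cite{Si} provides $\mu\in\Pi$ with $\sup_B\Phi(\mu,\cdot)\le Ch$. As $B=-B$, the same bound holds for $|\Phi(\mu,\cdot)|$. Finally, $\im(\op_h(a)u,u)=O(h)$ on $B$ by \eqref{calculus}, and complex symbols are handled by linearity.
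\end{proof}

\section{Sharp G\r{a}rding inequalities for systems}\label{sec:systems}

We call a closed set $F$ \emph{regular} if there is $r_0\in(0,1]$ such that, for every $p\in\partial F$, some unit vector $\nu$ satisfies
\begin{equation}\label{balls}
B(p+r_0\nu,r_0)\subset F,\qquad B(p-r_0\nu,r_0)\cap F=\emptyset,
\end{equation}
the balls being open. Half-spaces and closures of bounded $C^{1,1}$ domains are regular.

\begin{theo}\label{th:systems}
Let $m\in\R$. Consider inequality \eqref{garding} for $n\times n$ symbols $a\in S^m$ satisfying \eqref{hyp}, and for $u\in H^{m/2}(\R^d;\C^n)$ supported in $F$.
\begin{enumerate}
\item[(i)] If $F$ is regular, it holds with $\theta=1$.
\item[(ii)] For every closed set $F$, it holds with $\theta=2/3$, with a constant independent of $F$.
\item[(iii)] For the convex set $F=\{x\in\R^3:\ x_3\ge|x_1|,\ x_3\ge x_2^2\}$, there is a Hermitian $2\times2$ symbol for which it fails for every $\theta>2/3$, even for smooth $u$ with compact support in the interior of $F$.
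\end{enumerate}
\end{theo}

The proof occupies Sections \ref{sec:1} to \ref{sec:4}. We approximate the operator by an average of nonnegative Fourier multipliers, obtained by freezing $x$ at a random point $Y$. The main point is the choice of $Y$ near the boundary, in Section \ref{sec:3}. When $x$ is at distance $t\ll\sqrt h$ from $\partial F$, the point $Y$ usually sits on the boundary, but with probability about $t^2/h$ it lies at the much larger distance $h/t$.

\subsection{First step: freezing the coefficients}\label{sec:1}

By Lemma \ref{lem:LP}, parts (i) and (ii) follow from \eqref{G}. By \eqref{calculus}, the anti-Hermitian part of $b$ contributes $O(h|b|_r\|v\|^2)$ to \eqref{G}. We may thus assume that $b$ is Hermitian, vanishes for $|\xi|\ge4$, is nonnegative over $F$, and satisfies $|b|_r\le1$ with $r\ge d+5$.

A \emph{window system} consists of a $\sigma$-finite measure space $(\Omega,d\omega)$, a measurable map $Y:\Omega\to\R^d$, and a real measurable function $w(x,\omega)$ such that $x\mapsto w(x,\cdot)$ is a Lipschitz map into the unit sphere of $L^2(\Omega)$. We denote by $\Lambda$ its Lipschitz constant, and by $\E_x$ the expectation for the probability measure $w(x,\omega)^2d\omega$. The \emph{defect} of the system is
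\[
e(x)=|\E_x(Y-x)|+\E_x|Y-x|^2+\E_x\rho(Y).
\]
It will be bounded in all cases below.

\begin{lem}\label{lem:window}
For every window system with bounded defect, and all $v\in L^2$,
\[
\re(\op_h(b)v,v)\ge-C(d)\big(h^2\Lambda^2\|v\|^2+\|ev\|\,\|v\|\big).
\]
\end{lem}

\begin{proof}
Write $w_\omega=w(\cdot,\omega)$. By \eqref{lip} and Plancherel's theorem, the Fourier multiplier $b(y,hD)$ is bounded from below by $-\sqrt d\,\rho(y)$. Therefore
\begin{equation}\label{Q}
Q:=\int_\Omega\big(b(Y(\omega),hD)\,w_\omega v,\ w_\omega v\big)\,d\omega\ge-\sqrt d\int e\,|v|^2\,dx .
\end{equation}
Let $k(y,z)=(2\pi h)^{-d}\int e^{iz\cdot\xi/h}b(y,\xi)\,d\xi$. Then $k(y,-z)=k(y,z)^*$, and
\[
|\partial_y^\alpha k(y,z)|\le Ck_0(z)\quad\text{for }|\alpha|\le2,\qquad k_0(z):=h^{-d}\langle z/h\rangle^{-d-3}.
\]
The form $Q$ has kernel $\int w_\omega(x)w_\omega(x')k(Y(\omega),x-x')\,d\omega$. We insert the identity
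\[
2w_\omega(x)w_\omega(x')=w_\omega(x)^2+w_\omega(x')^2-(w_\omega(x)-w_\omega(x'))^2 .
\]
The first two terms give complex conjugate contributions, so that
\[
Q=\re\iint\big(\E_xk(Y,x-x')\,v(x'),v(x)\big)_{\C^n}\,dx\,dx'-Q',
\]
where
\[
|Q'|\le C\Lambda^2\iint|x-x'|^2k_0(x-x')\,|v(x)|\,|v(x')|\,dx\,dx'\le Ch^2\Lambda^2\|v\|^2 .
\]
The kernel of $\op_h(b)$ is $k(x,x-x')$, and Taylor's formula gives $|\E_xk(Y,z)-k(x,z)|\le Ce(x)k_0(z)$. Hence $|Q+Q'-\re(\op_h(b)v,v)|\le C\|ev\|\,\|v\|$. We conclude by \eqref{Q}.
\end{proof}

\subsection{Second step: arbitrary closed sets}\label{sec:2}

Fix a real even $g\in C_c^\infty(B(0,1))$ with $\|g\|=1$. For $0<\delta\le1$, the \emph{standard system at scale $\delta$} is
\[
\Omega=\R^d,\qquad Y(\omega)=\omega,\qquad w(x,\omega)=\delta^{-d/2}g\Big(\frac{\omega-x}\delta\Big).
\]
Here $\Lambda\le C/\delta$, $\E_xY=x$, and $|Y-x|\le\delta$ almost surely. So $e\le\rho+2\delta$. With $\delta=h^{2/3}$, Lemma \ref{lem:window} gives \eqref{G} for $\theta=2/3$. This proves (ii).

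\subsection{Third step: regular sets}\label{sec:3}

Now $F$ is regular, constants may depend on $r_0$, and $\delta=\sqrt h$. We may assume that $h$ is small, since otherwise \eqref{G} follows from \eqref{CV}. By Lemma \ref{lem:window}, it suffices to construct a window system with
\begin{equation}\label{goal}
\Lambda\le C/\delta,\qquad e\le C(h+\rho).
\end{equation}

The construction is local. Take a real $\chi\in C_c^\infty((-1,1)^d)$ such that the functions $\chi_j(x)=\chi(x/\delta-j)$, $j\in\Z^d$, satisfy $\sum\chi_j^2=1$. Then $\chi_j$ is supported in $B_j=B(\delta j,R\delta)$, with $R=\sqrt d$. Suppose that for each $j$ we have a system $(\Omega_j,Y_j,w_j)$, defined for $x\in B_j$ and satisfying \eqref{goal} there, uniformly in $j$. On the disjoint union of the $\Omega_j$, let $Y=Y_j$ and $w=\chi_jw_j$ on $\Omega_j$. The $B_j$ have bounded overlap, so this is a window system with $\Lambda\le C/\delta$. Its defect is at most $\sum\chi_j^2e_j$, and \eqref{goal} follows.

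\smallskip

\emph{Away from the boundary.} If $B_j'=B(\delta j,(R+1)\delta)$ does not meet $\partial F$, we use the standard system at scale $\delta$. If $B'_j\subset F$, then $e\le h$ on $B_j$. Otherwise $B'_j\cap F=\emptyset$, so that $\rho\ge\delta$ and $e\le\rho+2\delta\le3\rho$ on $B_j$.

\smallskip

\emph{Near the boundary.} Suppose that $B'_j$ contains a point $p\in\partial F$. Use orthonormal coordinates $x=(t,x')$ centered at $p$, with $t$ along the vector $\nu$ of \eqref{balls}. On $B_j$ we have $|x|\le R'\delta\le r_0/2$, where $R'=2R+1$. The inner ball in \eqref{balls} gives
\begin{equation}\label{inner}
\rho(s,y')\le(r_0^2+|y'|^2)^{1/2}-r_0\le|y'|^2/r_0\qquad\text{if }0\le s\le r_0 .
\end{equation}
If $x\in B_j$ and $t\le0$, the outer ball gives $\rho(x)\ge r_0-((r_0+t)^2+|x'|^2)^{1/2}\ge-t-|x'|^2/r_0$. Thus
\begin{equation}\label{outer}
\max(-t,0)\le\rho(x)+Ch\qquad\text{on }B_j .
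\end{equation}

We first define windows in the normal variable. Let $c_0=2R'^2$ and, for $|t|\le R'\delta$,
\[
t_*=\max\Big(t,\frac{2c_0h}{r_0}\Big),\qquad\varpi=\frac{t_*^2}{c_0h},\qquad\ell=\frac{c_0h}{t_*}.
\]
For $h$ small, $t_*\le R'\delta$, so that $\varpi\le1/2$. Also $\ell\le r_0/2$. Fix a real $g_1\in C_c^\infty(0,2)$ with
\[
\int g_1(s)^2\,\frac{ds}s=\int g_1(s)^2\,ds=1;
\]
it is obtained by normalizing and slightly dilating a bump concentrated near $1$. Equip $[0,\infty)$ with the sum of the Dirac mass at $0$ and of the measure $ds/s$ on $(0,\infty)$, and let
\[
w^1(t,0)=\sqrt{1-\varpi},\qquad w^1(t,s)=\sqrt\varpi\,g_1(s/\ell)\quad(s>0).
\]
This is a unit vector. The corresponding random variable $s$ satisfies
\begin{equation}\label{moments}
0\le s\le2\ell\le r_0,\qquad\E\,s=\varpi\ell=t_*,\qquad\E\,s^2\le2\ell t_*=2c_0h .
\end{equation}
Since $\varpi\le1/2$, we have $|\partial_{t_*}w^1(t,0)|\le(c_0h)^{-1/2}$. For $s>0$,
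\[
\partial_{t_*}w^1(t,s)=(c_0h)^{-1/2}\Big(g_1\Big(\frac s\ell\Big)+\frac s\ell\,g_1'\Big(\frac s\ell\Big)\Big),
\]
whose norm in $L^2(ds/s)$ is $C/\delta$, independently of $\ell$. So $t\mapsto w^1(t,\cdot)$ has Lipschitz constant at most $C/\delta$.

Let $w'(x',\omega')$ be the standard system at scale $\delta$ in $\R^{d-1}$, to be omitted if $d=1$. We set
\[
w_j\big(x,(s,\omega')\big)=w^1(t,s)\,w'(x',\omega'),\qquad Y_j(s,\omega')=(s,\omega').
\]
The Lipschitz constant is at most $C/\delta$. Let $x\in B_j$. By \eqref{moments} and \eqref{outer},
\[
|\E_x(Y_j-x)|=t_*-t\le\rho(x)+Ch,\qquad\E_x|Y_j-x|^2\le Ch .
\]
Almost surely $|\omega'|\le(R'+1)\delta$, so that $\rho(Y_j)\le Ch$ by \eqref{inner}. This proves \eqref{goal} on $B_j$, and with it (i).

\subsection{Fourth step: the counterexample}\label{sec:4}

Let $F$ be as in (iii). For $x\in\R^3$ and $\eta\in\R$, let
\[
p(x,\eta)=\begin{pmatrix}\eta^2+x_3&x_1+ix_2\eta\\ x_1-ix_2\eta&x_3\end{pmatrix},\qquad\det p=(x_3-x_2^2)\eta^2+x_3^2-x_1^2 .
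\]
For $x\in F$ the trace and determinant are nonnegative, so $p\ge0$.

We show that the symmetric differential operator $P=p(x,D_1)$ is not nonnegative in the interior of $F$. Take real functions $v\in C_c^\infty(-1/4,1/4)$ and $g\in C_c^\infty(\{x_3>\max(1/4,x_2^2)\})$, both nonzero, and let
\[
U(x)=g(x_2,x_3)\Big(v(x_1),\ \frac{x_2v'(x_1)-x_1v(x_1)}{x_3}\Big).
\]
The support of $U$ is a compact subset of the interior of $F$. The lower left entry of $P$ is $x_1-x_2\partial_1$. Hence $(PU,U)=\iint g^2I\,dx_2\,dx_3$, where
\begin{align*}
I(x_2,x_3)&=\int\Big(v'^2+x_3v^2-\frac{(x_1v-x_2v')^2}{x_3}\Big)dx_1\\
&=\Big(1-\frac{x_2^2}{x_3}\Big)\int v'^2\,dx_1+\int\Big(x_3-\frac{x_1^2+x_2}{x_3}\Big)v^2\,dx_1 .
\end{align*}
In particular $I(1/2,1/4)\le-\frac74\int v^2<0$. Choosing $g$ supported close to $(1/2,1/4)$, we obtain $(PU,U)<0$.

The dilations $(y_1,y_2,y_3)\mapsto(\e^2y_1,\e y_2,\e^2y_3)$ preserve $F$, and
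\begin{equation}\label{hom}
p(\e^2y_1,\e y_2,\e^2y_3,\e\eta)=\e^2p(y,\eta).
\end{equation}
Let $\chi\in C_c^\infty(\R^3)$ and $\beta\in C_c^\infty(\R^2)$ be nonnegative and equal to $1$ near the origin, and let $\psi$ be as in the proof of Proposition \ref{prop:opt}. The symbol
\[
a(x,\xi)=\chi(x)\,\psi(\xi_3)\,\xi_3^m\,\beta\Big(\frac{\xi_1}{\xi_3},\frac{\xi_2}{\xi_3}\Big)\,p\Big(x,\frac{\xi_1}{\xi_3}\Big)
\]
belongs to $S^m$ and satisfies \eqref{hyp}. We test it on
\[
u_\e(x)=\e^{-5/2}e^{ix_3/\e^3}\,U(\e^{-2}x_1,\e^{-1}x_2,\e^{-2}x_3),\qquad\e\to0,
\]
using the variables $x=(\e^2y_1,\e y_2,\e^2y_3)$ and $\xi=(\e^{-2}\zeta_1,\e^{-1}\zeta_2,\e^{-3}+\e^{-2}\zeta_3)$. Then
\[
(\op(a)u_\e,u_\e)=(2\pi)^{-3}\iint e^{iy\cdot\zeta}\big(a(x,\xi)\hat U(\zeta),U(y)\big)_{\C^2}\,dy\,d\zeta .
\]
As $\hat U$ decays rapidly, the region $|\zeta|\ge1/(2\e)$ contributes $O(\e^k)$ for every $k$. In the remaining region, $\e^3\xi_3=1+\e\zeta_3\in[1/2,3/2]$ and $\xi_1/\xi_3=\e\zeta_1/(1+\e\zeta_3)$. By \eqref{hom}, $\e^{3m-2}a(x,\xi)$ is bounded there by $C\langle\zeta\rangle^2$ for $y\in\supp U$, and converges pointwise to $p(y,\zeta_1)$. The same splitting applies to Sobolev norms. Therefore
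\[
(\op(a)u_\e,u_\e)=\e^{2-3m}\big((PU,U)+o(1)\big),\qquad\|u_\e\|_{H^{(m-\theta)/2}}^2=O(\e^{3\theta-3m}),
\]
and \eqref{garding} forces $3\theta\le2$. The proof of Theorem \ref{th:systems} is complete. \qed

\subsection{Remarks and extensions}

Part (iii) and Lemma \ref{lem:LP} show that Theorem \ref{th:VW} is false for matrix-valued $a$, even with $V$ scalar and Lipschitz and $W=0$. What breaks down is the Flow Lemma: when $a$ is a matrix, $e^{i\tau a/h}$ is no longer given by a single smooth phase.

Hypothesis \eqref{hyp} may be weakened to $\re a\ge-C\langle\xi\rangle^{m-1}$ over $F$, so that only the principal symbol matters. Theorems \ref{th:scalar} and \ref{th:systems}(ii) then extend to closed subsets of a compact manifold. Indeed, if $\sum\chi_j^2=1$ is a partition of unity subordinate to coordinate charts and $A$ has order $m$, then $A-\sum\chi_jA\chi_j$ has order $m-1$, and each $\chi_ju$ is supported in $F$.

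We have not tried to minimize the number of derivatives required of the symbol. Nor have we determined how much regularity of $\partial F$, below $C^{1,1}$, is needed for systems to gain a full derivative.

\section{Appendix: symbols and operators}\label{sec:app}

The following facts are classical; see \cite{CV}, \cite[Chapter 4]{Z} and \cite[Section 18.1]{H3}. They hold for scalar and for matrix-valued symbols. The integer $r_1$ depends only on $d$, and all constants are independent of $h\in(0,1]$.

Given an amplitude $\sigma\in C_b^\infty(\R^{3d})$, let $\mathrm{Op}_h(\sigma)$ be the operator whose kernel is the oscillatory integral $(2\pi h)^{-d}\int e^{i(x-y)\cdot\eta/h}\sigma(x,y,\eta)\,d\eta$. It equals $\op_h(\sigma)$ when $\sigma$ does not depend on $y$. By the Calder\'on--Vaillancourt theorem,
\begin{equation}\label{CV}
\|\mathrm{Op}_h(\sigma)\|\le C|\sigma|_{r_1}.
\end{equation}
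If a bounded sequence in $C_b^\infty$ converges locally uniformly to $\sigma$, the corresponding operators converge weakly to $\mathrm{Op}_h(\sigma)$.

For $a,b\in C_b^\infty(\R^{2d})$,
\begin{equation}\label{calculus}
\op_h(a)^*=\op_h(a^*+hc),\qquad\op_h(a)\op_h(b)=\op_h(ab+hc'),
\end{equation}
where $c$ and $c'$ depend on $h$, and satisfy $|c|_k\le C_k|a|_{k+r_1}$ and $|c'|_k\le C_k|a|_{k+r_1}|b|_{k+r_1}$ for all $k$.

If $a\in S^m$, then $\op(a)=\op_1(a)$ is bounded from $H^{s+m}$ to $H^s$ for every $s$. For $u\in H^{m/2}$, the expression $(\op(a)u,u)$ denotes the duality between $H^{-m/2}$ and $H^{m/2}$. If $\varphi\in S^0$ is scalar, then $[\op(a),\op(\varphi)]$ has its symbol in $S^{m-1}$. The operator norm of $\op(a)$, and each seminorm of the symbol of the commutator, are controlled by finitely many seminorms of $a$ and $\varphi$.

\end{document}
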